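\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathbf n}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Smoothness of the FK-Ising percolation density $\theta$\\ beyond polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every transitive graph of superpolynomial growth, the magnetisation of the Ising model is infinitely differentiable throughout the ordered phase, jointly in the temperature and the field $h\geq 0$. The same holds for all correlations of the plus state, which therefore undergoes no phase transition of any finite order above $\beta_c$.
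\end{abstract}

\section{Introduction}

The theorem of Lee \& Yang \cite{LY} confines the phase transitions of a ferromagnetic Ising model to zero magnetic field, but it does not say how many there are. One expects that on a homogeneous graph the spontaneous magnetisation is singular only at the critical inverse temperature $\beta_c$. This magnetisation equals the percolation density $\theta$ of the wired FK-Ising model, so the problem is the analogue of a question of Kesten \cite{Kesten} about Bernoulli percolation. Homogeneity matters, since Griffiths \cite{Griffiths} found singularities away from the critical point in diluted magnets.

Kesten's question was answered by Panagiotis \& Georgakopoulos \cite{PG}, who proved that the density of the infinite Bernoulli cluster of $\Z^d$ is analytic above $p_c$. The same is known for transitive graphs of polynomial growth \cite{MP} and for nonamenable ones \cite{HH}. Recently Diskin, Easo, Radhakrishnan, Sudakov \& Tassion \cite{DERST} determined the tail of the finite supercritical clusters on all transitive graphs.

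For the Ising model on $\Z^d$ the picture is also complete. Building on Bodineau's slab theorem \cite{Bodineau}, Duminil-Copin, Goswami \& Raoufi \cite{DGR} proved exponential mixing above $\beta_c$; see also \cite{GPPS}. Ott \cite{Ott} deduced that the free energy is analytic, and D'Alimonte \& Gassmann \cite{DG} that $\theta$ is. These proofs rest on renormalisation, which is not available when balls grow faster than polynomially. For such graphs, the best results we are aware of are those of Raoufi \cite{Raoufi}, that in the amenable case $\theta$ is continuous away from $\beta_c$ and the free energy is differentiable, and of Hutchcroft \cite{Hutchcroft}, that $\theta$ is locally H\"older continuous on nonamenable Cayley graphs.

In this paper we prove that $\theta$ is $C^\infty$ above $\beta_c$, with Gevrey bounds on its derivatives, on every transitive graph that grows at least like $r^d$ for some $d>8$ (Theorem~\ref{main}). This includes every Cayley graph of every group that is not virtually nilpotent, amenable or not. The result falls short of the full analogue of Kesten's question in two respects. Our argument gives analyticity only for nonamenable graphs, and it does not apply to polynomial growth of degree at most $8$.

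\medskip
As in \cite{Kesten,PG}, we write $\theta$ as a series of functions that depend on finitely many edges, and estimate the terms in the complex plane. The terms are now rational functions, so we must locate the zeros of the partition function in the temperature variable. This takes three steps, which are valid on any graph of bounded degree.

In Section~\ref{sec compare} we prove a quantitative form of the Lee--Yang theorem. It implies that for complex fields $h$ with nonnegative real part,
\[
\re\,\la\sigma_x\ra_{h}\ \geq\ \la\sigma_x\ra_{\re h}.
\]
Thus in the ordered phase the real part of the magnetisation stays away from $0$ on the whole Lee--Yang domain. In Section~\ref{sec trade} we use this in a maximum principle, and show that lowering the temperature enlarges the zero-free domain at a rate governed by the Dirichlet form of the graph. In Section~\ref{sec zeros} we spend the room so gained on complex couplings. For a ball of radius $L$ with plus boundary condition, no zeros remain within distance $cL^{-2}$ of a given supercritical $\beta$.

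It then suffices to show that the magnetisation in this ball converges faster than any power of $L$. The error is bounded by the probability that a cluster of a double random current is large but misses the boundary. The same maximum principle shows that such a cluster has a fair chance of being adjacent to the cluster of the boundary in many places, and a martingale argument shows that this is very unlikely (Section~\ref{sec tail}). Section~\ref{sec other} treats the other correlations and the free energy.

\section{Preliminaries}

\subsection{Graph theory}

Let $G=(V,E)$ be an infinite connected graph with degrees at most $\Delta$. We fix a vertex $o$, and write $B(x,r)$ for the ball of radius $r$ around $x$, and $B_r=B(o,r)$. The set of edges with exactly one endvertex in $S\subset V$ is denoted by $\partial S$. For a finitely supported $f:V\to\mathbb R$ and a finite $K\subset V$, let
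\[
\En(f)=\sum_{uv\in E}\big(f(u)-f(v)\big)^2,\qquad \capa(K)=\inf\{\En(f): f=1\text{ on }K\}.
\]
We call $w:V\to[0,1]$ a \emph{Hardy weight} for a finite set $\Lambda$ if $\sum_u w(u)f(u)^2\leq\En(f)$ for every $f$ supported in $\Lambda$.

We will consider transitive graphs satisfying
\begin{equation}\label{growth}
|B_r|\geq c\,r^d\quad\text{for all } r\geq1,\text{ where } c>0\text{ and } d>8.
\end{equation}
By the theorems of Gromov and Trofimov (see \cite[\S5]{Woess}), a transitive graph either has polynomial growth of some integer degree, or satisfies \eqref{growth} for every $d$.

\begin{lemma}\label{geometry}
Let $G$ be transitive. For $L\geq1$, the constant $1/(128\Delta L^2)$ is a Hardy weight for $B_L$. If \eqref{growth} holds, then there is $c'>0$ such that $\capa(K)\geq c'|K|^{1-2/d}$ for all finite $K$.
\end{lemma}
\begin{proof}
Let $\rho(k)$ be the least $r$ with $|B_r|\geq k$. The inequality of Coulhon \& Saloff-Coste \cite{CSC}, extended to all transitive graphs in \cite{LMS}, states that $|\partial S|\geq |S|/(2\rho(2|S|))$ for finite nonempty $S$.

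As $B_{3L+1}$ contains two disjoint balls of radius $L$, we get $|S|\leq 8L|\partial S|$ for $S\subset B_L$. Apply this to the level sets of $f^2$, where $f$ is supported in $B_L$. By Cauchy--Schwarz,
\[
\|f\|_2^2\leq 8L\sum_{uv\in E}|f(u)^2-f(v)^2|\leq 8L\sqrt{2\Delta\,\En(f)}\;\|f\|_2 ,
\]
which is the first claim. Under \eqref{growth} we get $|\partial S|\geq c''|S|^{1-1/d}$. This implies the Sobolev inequality $\|f\|^2_{2d/(d-2)}\leq C\En(f)$ \cite[\S4]{Woess}, and hence the second claim.
\end{proof}

\subsection{The Ising model}\label{sec ising}

For a finite set $\Lambda\subset V$, couplings $J=(J_e)_{e\in E}$ and $z\in\C^\Lambda$, let
\[
P_\Lambda(J,z)=\sum_{S\subset\Lambda}z^S e^{-2J(\partial S)},\qquad\text{where } z^S=\prod_{u\in S}z_u,\quad J(\partial S)=\sum_{e\in\partial S}J_e .
\]
We put $\sigma_u=-1$ for $u\in S$ and $\sigma_u=1$ for all other $u\in V$. With $z_u=e^{-2h_u}$, the summands are proportional to the weights of the Ising model in $\Lambda$ with plus boundary condition and fields $h_u$. We write $\la\cdot\ra_\Lambda$ for the normalised average, which makes sense for complex parameters whenever $P_\Lambda\neq0$.

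For nonempty $K\subset\Lambda$ we define
\[
N_K=\sum_{K\subset S\subset\Lambda}z^{S\setminus K}e^{-2J(\partial S)},\qquad D_K=P_{\Lambda\setminus K},\qquad R_K=N_K/D_K .
\]
These do not depend on the variables $z_u$ with $u\in K$. For a single vertex $x$,
\begin{equation}\label{odds}
P_\Lambda=D_x(1+z_xR_x)\qquad\text{and}\qquad\la\sigma_x\ra_\Lambda=\frac{1-z_xR_x}{1+z_xR_x}.
\end{equation}

Let $\sigma_A=\prod_{u\in A}\sigma_u$. For nonnegative couplings and fields, Griffiths' inequalities say that $\la\sigma_A\ra_\Lambda$ is nonnegative, increasing in the couplings and fields, and decreasing in $\Lambda$; see \cite[Chapter 3]{FV}. For constant couplings $\beta$ and a constant field $h\geq0$, the limit $\Lambda\uparrow V$ is the plus state $\la\cdot\ra$. We set
\[
\theta(\beta,h)=\la\sigma_o\ra,\qquad\theta_L(\beta,h)=\la\sigma_o\ra_{B_L},\qquad\beta_c=\inf\{\beta:\theta(\beta,0)>0\}.
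\]
Then $\theta(\beta,0)$ is the probability that $o$ lies in an infinite cluster of the wired FK-Ising model with $p=1-e^{-2\beta}$. Transitive graphs satisfying \eqref{growth} have $\beta_c<\infty$ \cite{DGRSY}.

We need the following inequality of Ding, Song \& Sun, which we have rewritten using the spin flip symmetry.

\begin{theorem}[{\cite[Theorem 1.1]{DSS}}]\label{dss}
Consider the Ising model on a finite graph with nonnegative couplings. For every nonnegative field $h=(h_u)$, every real field $b=(b_u)$ and every vertex $v$, we have $\la\sigma_v\ra_{h+b}+\la\sigma_v\ra_{h-b}\leq2\la\sigma_v\ra_h$.
\end{theorem}

We also need random currents. A \emph{current} on a finite multigraph $H$ with couplings $J\geq0$ is a function $\n:E(H)\to\{0,1,2,\dots\}$. Its weight is $W(\n)=\prod_eJ_e^{\n_e}/\n_e!$, and $\partial\n$ is the set of vertices whose incident currents have an odd sum. Let $Z_H^A$ be the total weight of the currents with $\partial\n=A$, and let $\PP_H^A$ be the probability measure on them proportional to $W$. If the spin of a vertex $\g$ is fixed to be $+1$, then $\la\sigma_v\ra_H=Z_H^{\{v,\g\}}/Z_H^\emptyset$.

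\begin{lemma}[Switching lemma, {\cite[Lemma 2.2]{ADS}}]\label{switching}
Let $H$ be a subgraph of $H'$, let $x,y$ be distinct vertices of $H$, and let $A\subset V(H')$. Then
\[
Z_H^{\{x,y\}}Z_{H'}^{A}=\sum W(\n)W(\n'),
\]
where the sum is over currents $\n$ on $H$ and $\n'$ on $H'$ such that $\partial\n=\emptyset$, $\partial\n'=A\triangle\{x,y\}$, and $x$ is joined to $y$ by a path of $H$ on which $\n+\n'>0$.
\end{lemma}

\subsection{Smoothness}

Our criterion for smoothness is a standard consequence of the two-constants theorem. Given $\beta_1$, let
\[
U(\varepsilon)=\{(\beta,h)\in\C^2:\operatorname{dist}(\beta,[\beta_1,\infty))<\varepsilon,\ \re h>-\varepsilon\}.
\]

\begin{lemma}\label{criterion}
Let $\beta_1<\beta_2$, let $c,\xi\in(0,1]$ and let $C<\infty$. Suppose that for every integer $L\geq1$,
\begin{enumerate}
\item $f_L$ is holomorphic on $U(cL^{-2})$, and $|f_L|\leq CL^C$ there;
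\item $|f_L-f|\leq Ce^{-cL^\xi}$ on $[\beta_1,\beta_2+1]\times[0,\infty)$.
\end{enumerate}
Then $f$ is $C^\infty$ on $[\beta_1,\beta_2]\times[0,\infty)$, and for some $C'$ its partial derivatives of order $k$ are bounded there by $(C')^{k+1}(k!)^{1+2/\xi}$.
\end{lemma}
\begin{proof}
In the unit disk slit along $[0,1]$, the harmonic measure of the slit is at least some $\omega>0$ from every point of modulus at most $1/2$. Suppose that $F$ is holomorphic near the closed bidisk of radius $\varepsilon$ around $0$, with $|F|\leq M$ on the bidisk and $|F|\leq\mu\leq M$ on $[0,\varepsilon]^2$. Applying the two-constants theorem in each variable in turn gives $|F|\leq M(\mu/M)^{\omega^2}$ on the bidisk of radius $\varepsilon/2$.

We use this for $F=f_{L+1}-f_L$ and $\varepsilon=c(L+1)^{-2}/2$, around any point of $[\beta_1,\beta_2]\times[0,\infty)$. By Cauchy's estimates, the derivatives of $F$ of order $k$ at that point are at most $k!\,C_1^{k+1}L^{2k}e^{-2c_1L^\xi}$, for some constants $C_1,c_1>0$. Since $L^{2k}e^{-c_1L^\xi}\leq C_2^k(k!)^{2/\xi}$, the series $f=f_1+\sum_L(f_{L+1}-f_L)$ can be differentiated term by term, and the bound follows.
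\end{proof}

\section{Smoothness of $\theta$}

This section is devoted to our main result. Derivatives at $h=0$ are one-sided.

\begin{theorem}\label{main}
Let $G$ be a transitive graph satisfying \eqref{growth}. Then $\theta$ is $C^\infty$ on $(\beta_c,\infty)\times[0,\infty)$. Moreover, for all $\beta_c<\beta_1<\beta_2$ there is a constant $C$ such that for every $k$, the partial derivatives of $\theta$ of order $k$ are bounded on $[\beta_1,\beta_2]\times[0,\infty)$ by $C^{k+1}(k!)^{1+2d/(d-8)}$.
\end{theorem}

Neither transitivity nor \eqref{growth} will be used before Section~\ref{sec tail}.

\subsection{Comparing complex fields with real ones}\label{sec compare}

The Lee--Yang theorem amounts to the bound $|R_x|\leq1$ on the unit polydisk. We sharpen it by an induction on the number of vertices, in the spirit of the original proof \cite{LY}. Other inequalities for complex fields were obtained by Dunlop \cite{Dunlop}. We write $|z|$ for the vector $(|z_u|)_u$.

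\begin{lemma}\label{compare}
If $J\geq0$ and $|z_u|\leq1$ for all $u$, then $|N_K(z)|\leq R_K(|z|)\,|D_K(z)|$.
\end{lemma}

By \eqref{odds}, this implies the inequality displayed in the introduction whenever $P_\Lambda\neq0$.

\begin{proof}
Contract $K$ into a vertex $x$. An edge from $u\in\Lambda\setminus K$ to $V\setminus\Lambda$ can be absorbed into $z_u$, and an edge from $K$ to $V\setminus\Lambda$ multiplies both sides by the same factor. So we may work on a finite graph with vertex set $X\ni x$ and no boundary. By continuity we may assume that $a_{uv}:=e^{-2J_{uv}}<1$ for all distinct $u,v\in X$.

We prove by induction on $|X|$ that $D_x(z)\neq0$ and $|R_x(z)|\leq R_x(|z|)$ on the closed unit polydisk. Note that $0<R_x(|z|)\leq1$ by Griffiths' inequality. The case $|X|=1$ is trivial.

Let $u\neq x$. The polynomial $D_x$ is the partition function of the graph on $X\setminus\{x\}$, evaluated at $(a_{xv}z_v)_v$. Denoting the quantities of that graph by primes, \eqref{odds} gives
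\[
D_x=D'_u\,(1+sz_u),\qquad\text{where } s=a_{xu}R'_u .
\]
Let $s_0$ be the value of $s$ when $z$ is replaced by $|z|$. By induction $D_u'\neq0$ and $|s|\leq s_0<1$. Hence $D_x\neq0$.

Let $\kappa$ be the maximum of $|R_x(z)|/R_x(|z|)$ over the closed polydisk, attained at $z$, and suppose that $\kappa>1$. If $|z_u|=1$ for all $u\neq x$, then replacing $S$ by its complement gives $N_x=z^{X\setminus\{x\}}\overline{D_x}$. In that case $|R_x(z)|=1=R_x(|z|)$, a contradiction. So $t:=|z_u|<1$ for some $u\neq x$.

Let $f$ and $g$ denote $R_x$ as a function of the $u$th variable, the other variables being frozen at $z_v$ and at $|z_v|$ respectively. Then for some constants $b,b_0$,
\[
f(\zeta)=f(0)+\frac{b\,\zeta}{1+s\zeta},\qquad g(\zeta)=g(0)+\frac{b_0\,\zeta}{1+s_0\zeta}.
\]
Setting $z_u=0$ amounts to deleting $u$, replacing each $z_v$ by $a_{uv}z_v$, and multiplying $R_x$ by $a_{ux}$. Thus $|f(0)|\leq g(0)$ by induction, and in particular $t>0$. Define $\tau\in(0,1)$ and $\zeta$ by
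\[
\tau=\frac{t(1+s_0)}{1+s_0t},\qquad\frac1\zeta=\frac{\tau}{z_u}-(1-\tau)s .
\]
We have $|1/\zeta|\geq\tau/t-(1-\tau)s_0=1$, so $|\zeta|\leq1$. These choices give
\[
f(z_u)=(1-\tau)f(0)+\tau f(\zeta)\qquad\text{and}\qquad g(t)=(1-\tau)g(0)+\tau g(1).
\]
On the unit circle $|f|\leq\kappa g(1)$, hence $|f(\zeta)|\leq\kappa g(1)$ by the maximum modulus principle. Therefore
\[
|f(z_u)|\leq(1-\tau)g(0)+\tau\kappa g(1)<\kappa g(t),
\]
contradicting the choice of $z$.
\end{proof}

\subsection{Trading temperature for field}\label{sec trade}

Given $\gamma>0$, we say that $(\Lambda,J)$ is \emph{$\gamma$-magnetised} if $J\geq0$ and, at zero field, $\la\sigma_x\ra_\Lambda\geq\tanh(3\gamma/2)$ for all $x\in\Lambda$. Equivalently, $R_x\leq e^{-3\gamma}$ at $z\equiv1$. By Griffiths' inequalities, this property passes to subsets of $\Lambda$. It also implies that $R_K\leq e^{-3\gamma}$ at $z\equiv1$ for every nonempty $K$, since contracting $K$ amounts to adding infinite couplings. Set
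\[
c_\gamma=\tfrac14\tanh^3\gamma,
\]
and note that $c_\gamma\leq\gamma$.

Raising a coupling acts on the partition function as a second order differential operator in the fields, a point of view exploited by Lieb \& Sokal \cite{LS}. The next lemma is a maximum principle for this evolution. Optimising over the field, in their case a real one, is also the method of \cite{DSS}.

\begin{lemma}\label{trade}
Let $(\Lambda,J)$ be $\gamma$-magnetised, let $w$ be a Hardy weight for $\Lambda$, and let $t\in[0,1]$. Suppose that $|z_u|\leq e^{c_\gamma tw(u)}$ for all $u\in\Lambda$. Then $P_\Lambda(J+t,z)\neq0$, and for every nonempty $K\subset\Lambda$,
\begin{equation}\label{RK}
|R_K(J+t,z)|\leq\exp\big(-3\gamma-c_\gamma t\capa(K)\big).
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $|\Lambda|$, starting from $P_\emptyset=1$. The induction hypothesis for $\Lambda\setminus K$ shows that $D_K\neq0$ on the polydisk in question. By \eqref{odds}, it is therefore enough to prove \eqref{RK}.

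Let $M(t)>0$ be the maximum of $|R_K(J+t,\cdot)|$ over the polydisk. It is attained at a point of the form
\[
z_u=\exp\big(c_\gamma tw(u)+i\vartheta_u\big),\qquad\vartheta\in\mathbb R^{\Lambda\setminus K}.
\]
Lemma~\ref{compare} gives $M(0)\leq e^{-3\gamma}$. Regard $R_K$ as a smooth function of $(t,\vartheta)$, periodic in $\vartheta$. Then $\log M$ is Lipschitz. Wherever it is differentiable, its derivative equals $\partial_t\log|R_K|$ at any maximising $\vartheta$. We fix $t$ and such a $\vartheta$, and show that this derivative is at most $-c_\gamma\capa(K)$.

Let $\la\cdot\ra_-$ and $\la\cdot\ra_+$ be the averages with respect to the summands of $N_K$ and $D_K$ respectively; both sums are nonzero. Let $\chi_u$ be the indicator of $\{\sigma_u=-1\}$. For $u,v\in V$ put
\begin{gather*}
a_u=\la\chi_u\ra_-,\qquad b_u=\la\chi_u\ra_+,\qquad\lambda_u=a_u-b_u,\qquad\mu_u=\re(1-a_u-b_u),\\
H_{uv}=\big(\la\chi_u\chi_v\ra_--a_ua_v\big)-\big(\la\chi_u\chi_v\ra_+-b_ub_v\big).
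\end{gather*}
On $K$ we have $(\lambda_u,\mu_u)=(1,0)$, and outside $\Lambda$ we have $(\lambda_u,\mu_u)=(0,1)$. In both cases $H_{uv}=0$ for all $v$.

On $\Lambda\setminus K$, the vector $\lambda$ and the matrix $H$ are the gradient and the Hessian of $\log R_K$ in the variables $\log z_u$. Since we are at a maximum over the polydisk, each $\lambda_u$ is real and nonnegative, and $\re H$ is positive semidefinite. As $H_{uu}=\lambda_u(1-a_u-b_u)$, we obtain, for all $u,v\in V$,
\begin{equation}\label{psd}
\lambda_u\mu_u\geq0\qquad\text{and}\qquad|\re H_{uv}|\leq\sqrt{\lambda_u\mu_u\lambda_v\mu_v}.
\end{equation}

Let $\nu_u=\lambda_u+\mu_u=\re\la\sigma_u\ra_+$. For $u\in\Lambda\setminus K$, the induction hypothesis and \eqref{odds} give $\la\sigma_u\ra_+=(1-y)/(1+y)$ with $|y|\leq e^{-2\gamma}$. For all other $u$ we have $\nu_u=1$. Hence
\[
\tanh\gamma\leq\nu_u\leq\coth\gamma\qquad\text{for all }u\in V.
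\]
Together with \eqref{psd} this forces $\mu_u\geq0$. We can thus write
\[
\lambda_u=\nu_u\sin^2\varphi_u,\qquad\mu_u=\nu_u\cos^2\varphi_u,\qquad\varphi_u\in[0,\pi/2].
\]
The function $\varphi$ equals $\pi/2$ on $K$ and vanishes outside $\Lambda$.

The indicator of $\{\sigma_u\neq\sigma_v\}$ is $\chi_u+\chi_v-2\chi_u\chi_v$. Using the identity $2(a_ua_v-b_ub_v)=\lambda_u(a_v+b_v)+\lambda_v(a_u+b_u)$, we find that for every edge $uv$,
\[
-\frac12\,\frac{\partial\log R_K}{\partial J_{uv}}=\lambda_u(1-a_v-b_v)+\lambda_v(1-a_u-b_u)-2H_{uv}.
\]
By \eqref{psd}, the real part of the right-hand side is at least
\[
\big(\sqrt{\lambda_u\mu_v}-\sqrt{\lambda_v\mu_u}\big)^2=\nu_u\nu_v\sin^2(\varphi_u-\varphi_v)\geq\frac{4\tanh^2\gamma}{\pi^2}\,(\varphi_u-\varphi_v)^2 .
\]
We sum over the edges, and add the contribution of the growing radii. Since $\lambda_u\leq\varphi_u^2\coth\gamma$ and $w$ is a Hardy weight,
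\begin{align*}
\partial_t\log|R_K|&\leq-\frac{8\tanh^2\gamma}{\pi^2}\,\En(\varphi)+c_\gamma\sum_{u\in\Lambda\setminus K}w(u)\lambda_u\\
&\leq-\Big(\frac8{\pi^2}-\frac14\Big)\tanh^2\gamma\ \En(\varphi)\ \leq\ -c_\gamma\capa(K),
\end{align*}
where the last step uses $\En(\varphi)\geq(\pi/2)^2\capa(K)$.
\end{proof}

\subsection{A zero-free region for the temperature}\label{sec zeros}

It is classical that spare room in the fields allows for complex couplings \cite{LP,Ruelle}. The proof below is a special case of the Asano--Ruelle contraction method, written out to keep track of the local sizes.

\begin{theorem}\label{zeros}
For all $\gamma>0$, $\delta\in(0,1]$ and $\Delta$ there is $\eta>0$ with the following property. Let $(\Lambda,J)$ be $\gamma$-magnetised, let $w$ be a Hardy weight for $\Lambda$, and let $\zeta\in\C^E$ satisfy $|\zeta_{uv}|\leq\eta\min\{w(u),w(v)\}$. Then
\[
P_\Lambda(J+2\delta+\zeta,z)\neq0\qquad\text{whenever } |z_u|\leq e^{4\eta w(u)}\text{ for all }u.
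\]
If moreover $|z_u|\leq e^{2\eta w(u)}$ for all $u$, and $w>0$ on $A$, then
\begin{equation}\label{bounded}
|\la\sigma_A\ra_\Lambda|\leq\prod_{u\in A}\frac{3}{1-e^{-2\eta w(u)}} .
\end{equation}
\end{theorem}
\begin{proof}
By Lemma~\ref{trade}, $P_\Lambda(J+\delta,\cdot)$ has no zero in the closed polydisk with radii $e^{c_\gamma\delta w(u)}$. We add $\delta+\zeta_e$ to the couplings one edge at a time. For $e=uv$ let
\[
w_e=\min\{w(u),w(v)\}\qquad\text{and}\qquad\kappa=e^{-c_\gamma\delta w_e/(2\Delta)}.
\]
We claim that, for small $\eta$, the polydisk remains zero-free after the step for $e$ if its radii at $u$ and $v$ are multiplied by $\kappa$. The final radii are then at least $e^{c_\gamma\delta w(u)/2}$, which suffices when $8\eta\leq c_\gamma\delta$.

Fix $z$ in the smaller polydisk. Let $Q(s)$ be the partition function before the step, with $z_u,z_v$ replaced by $sz_u,sz_v$. (An endvertex outside $\Lambda$ carries no variable.) This polynomial has degree at most $2$ and no zero with $|s|\leq1/\kappa$. So
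\[
Q(s)=Q(0)(1+\alpha_1s)(1+\alpha_2s)\qquad\text{with }|\alpha_1|,|\alpha_2|<\kappa.
\]
Its linear term collects exactly the sets $S$ with $e\in\partial S$. Hence the partition function after the step equals
\[
Q(0)\big(1+a(\alpha_1+\alpha_2)+\alpha_1\alpha_2\big),\qquad\text{where } a=e^{-2\delta-2\zeta_e}.
\]
Let $a_0=e^{-2\delta}$. As $|a_0+\alpha_1|\leq|1+a_0\alpha_1|$, we have
\[
|1+a_0(\alpha_1+\alpha_2)+\alpha_1\alpha_2|\geq(1-|\alpha_2|)\,|1+a_0\alpha_1|>(1-\kappa)(1-a_0).
\]
If $\eta\leq\delta$, then $|a-a_0|\,|\alpha_1+\alpha_2|\leq4\eta w_e$. Since $1-\kappa\geq c_\gamma\delta w_e/(4\Delta)$, the claim holds with $\eta=c_\gamma\delta(1-a_0)/(16\Delta)$.

For \eqref{bounded}, note that $P_\Lambda$ is affine in $z_u$ and has no zero with $|z_u|\leq e^{4\eta w(u)}$. So at a point with $|z_u|\leq e^{2\eta w(u)}$, replacing $z_u$ by $0$ multiplies $|P_\Lambda|$ by at most $1/(1-e^{-2\eta w(u)})$. Doing this successively for all $u$ in a set $A'\subset A$ bounds the average of $\prod_{u\in A'}\mathbf 1_{\{\sigma_u=1\}}$. It remains to expand $\sigma_A=\prod_{u\in A}(2\cdot\mathbf 1_{\{\sigma_u=1\}}-1)$.
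\end{proof}

\subsection{Stretched exponential decay of $\theta_L-\theta$}\label{sec tail}

From now on $G$ is transitive and satisfies \eqref{growth}. Fix $\beta_c<\beta_1<\beta_2$, and choose $\delta\in(0,1]$ with $\beta_0:=\beta_1-2\delta>\beta_c$. Define $\gamma$ by $\tanh(3\gamma/2)=\theta(\beta_0,0)$. Then
\begin{equation}\label{magnetised}
(\Lambda,J)\text{ is $\gamma$-magnetised for every finite $\Lambda$ and every } J\geq\beta_0 .
\end{equation}
In this subsection $\beta\in[\beta_1,\beta_2+1]$ and $h\geq0$ are real. The positive constants $c,C$ may change from line to line, and depend only on $G$, $d$ and the parameters just fixed. Put $\xi=1-8/d$.

\begin{theorem}\label{decay}
We have $0\leq\theta_L-\theta\leq Ce^{-cL^\xi}$ for every $L\geq1$.
\end{theorem}

We bound the size of a finite cluster through the number of edges joining it to the infinite one. This strategy comes from Bernoulli percolation \cite{HH,DERST}. The first step is to show that deleting a set $K$ cannot demagnetise its whole boundary.

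Let $\emptyset\neq K\subset\Lambda$, and consider the Ising model in $\Lambda$ with $K$ and all edges meeting $K$ deleted. Write $m_v(K)$ for its magnetisation at $v\notin K$, so that $m_v(K)=1$ for $v\notin\Lambda$. In sums over $uv\in\partial K$, the endvertex outside $K$ is $v$.

\begin{lemma}\label{deleted}
We have $\sum_{uv\in\partial K}m_v(K)^2\geq c|K|^{1-4/d}$.
\end{lemma}
\begin{proof}
Let $Y=\beta\sum_{uv\in\partial K}\sigma_v$, and let $\la\cdot\ra_s$ be the measure with $K$ deleted, tilted by $e^{sY}$. The ratio $R_K$ of the original model equals $\la e^{-Y}\ra_0/\la e^Y\ra_0$. Therefore
\[
-\log R_K=\int_0^1\big(\la Y\ra_s+\la Y\ra_{-s}\big)\,ds\leq2\beta\sum_{uv\in\partial K}m_v(K)
\]
by Theorem~\ref{dss}, in which we count the boundary condition as part of the nonnegative field.

On the other hand, Lemma~\ref{trade} with $J\equiv\beta-\delta$, $t=\delta$ and $w\equiv0$ gives $-\log R_K\geq c_\gamma\delta\capa(K)$. Lemma~\ref{geometry} now yields $\sum_{uv\in\partial K}m_v(K)\geq c|K|^{1-2/d}$. The claim follows by Cauchy--Schwarz, as $|\partial K|\leq\Delta|K|$.
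\end{proof}

Next we express the influence of the boundary through two currents on nested graphs, as in \cite{ADS,DGR}. Fix a finite $\Lambda\supset B_L$ and a number $J^*>0$. Let $H$ be the multigraph on $\Lambda\cup\{\g\}$ with the following edges:
\begin{itemize}
\item the edges of $G$ meeting $\Lambda$, with coupling $\beta$, all vertices outside $\Lambda$ being identified with $\g$; we call these \emph{lattice edges};
\item an edge $u\g$ with coupling $h$ for every $u\in\Lambda$.
\end{itemize}
Let $H'$ be obtained from $H$ by adding an edge $u\g$ with coupling $J^*$ for every $u\in\Lambda\setminus B_L$. Then $\la\sigma_o\ra_H=\la\sigma_o\ra_\Lambda$, and $\la\sigma_o\ra_{H'}\to\theta_L$ as $J^*\to\infty$.

Sample $(\n,\n')$ from $\PP=\PP_H^\emptyset\otimes\PP_{H'}^{\{o,\g\}}$. Call an edge \emph{open} if it belongs to $H$ and $\n+\n'$ is positive on it. Let $C_o$ and $C_\g$ be the vertex sets of the open clusters of $o$ and $\g$. Lemma~\ref{switching} with $A=\emptyset$ gives
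\begin{equation}\label{difference}
\la\sigma_o\ra_{H'}-\la\sigma_o\ra_H=\la\sigma_o\ra_{H'}\,\PP(\g\notin C_o)\leq\PP(\g\notin C_o).
\end{equation}
Let $\mathcal A_n$ be the event $\{\g\notin C_o,\ |C_o|=n\}$. On this event, let $T$ be the number of lattice edges joining $C_o$ to $C_\g$.

\begin{lemma}\label{many}
There is $c>0$ such that, with $t_n=cn^{1-4/d}$, we have for all $n\geq1$
\[
\PP(\mathcal A_n,\ T\geq t_n)\geq\frac{t_n}{\Delta n}\,\PP(\mathcal A_n).
\]
\end{lemma}
\begin{proof}
Condition on $C_o=K$, where $K\subset\Lambda$ and $|K|=n$. This event is determined by the currents on the edges meeting $K$, and it forces both currents to vanish between $K$ and $\Lambda\setminus K$. The parity constraint at $\g$ follows from those at the other vertices. Hence the restrictions of $\n$ and $\n'$ to $H-K$ and $H'-K$ are independent, with laws $\PP^\emptyset_{H-K}$ and $\PP^\emptyset_{H'-K}$.

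For $v\in\Lambda\setminus K$, Lemma~\ref{switching} with $A=\{v,\g\}$ and Griffiths' inequalities give
\[
\PP(v\in C_\g\mid C_o=K)=\la\sigma_v\ra_{H-K}\,\la\sigma_v\ra_{H'-K}\geq m_v(K)^2 .
\]
Edges from $K$ to $V\setminus\Lambda$ always count towards $T$. So by Lemma~\ref{deleted}, the conditional expectation of $T$ is at least $2t_n$ for a suitable $c$. Since $T\leq\Delta n$, the conditional probability of $\{T\geq t_n\}$ is at least $t_n/(\Delta n)$.
\end{proof}

The bound in the opposite direction uses the fluctuation argument of Aizenman, Kesten \& Newman \cite{AKN}; see also Tim\'ar \cite{Timar}.

\begin{lemma}\label{few}
For all $n\geq1$ and $t>0$ we have $\PP(\mathcal A_n,\ T\geq t)\leq2e^{-ct^2/n}$.
\end{lemma}
\begin{proof}
Condition on the parities of $\n$ and $\n'$ on the lattice edges, and on their values on all other edges. Call a lattice edge \emph{free} if both currents are even on it. The free edges are now open independently with probability $p=1-\cosh^{-2}\beta$, and the states of all other edges are determined. Let $\omega_e$ be the indicator that $e$ is open.

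Let $X$ be the sum of $\omega_e-p$ over the free edges meeting $C_o$. Let $X'$ be the same sum over the free edges that meet $C_o$ but not $C_\g$. On $\mathcal A_n$, the lattice edges between the two clusters are closed, and hence free. Thus $X'-X=pT$, and $T\geq t$ implies that $X\leq-pt/2$ or $X'\geq pt/2$.

Explore $C_o$ by revealing the free edges meeting it one at a time. This exhibits $X$, on $\mathcal A_n$, as the position after at most $\Delta n$ steps of a random walk with independent centred Bernoulli increments. The same is true of $X'$: first reveal $C_\g$ and all free edges meeting it, and start the walk only when exploring $C_o$ through the remaining edges. By Hoeffding's maximal inequality, each of the two possibilities occurs together with $\mathcal A_n$ with probability at most $\exp(-p^2t^2/(2\Delta n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Lemmas~\ref{many} and~\ref{few} give
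\[
\PP(\mathcal A_n)\leq\frac{2\Delta n}{t_n}\,e^{-ct_n^2/n}\leq Cn\,e^{-cn^{\xi}}.
\]
As $\partial\n'=\{o,\g\}$, there is a path from $o$ to $\g$ in $H'$ along which $\n'>0$. If $\g\notin C_o$, then the last edge of this path is not in $H$. So $C_o$ meets $\Lambda\setminus B_L$, and $|C_o|>L$. The right-hand side of \eqref{difference} is therefore at most
\[
\sum_{n>L}\PP(\mathcal A_n)\leq Ce^{-cL^\xi}.
\]
This bound does not depend on $J^*$ or $\Lambda$. We conclude by letting $J^*\to\infty$ and then $\Lambda\uparrow V$.
\end{proof}

\subsection{Expanding $\theta$ as a sum of rational functions}\label{sec proof}

We now have both inputs for the series $\theta=\theta_1+\sum_L(\theta_{L+1}-\theta_L)$.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{geometry}, the constant $w=1/(128\Delta L^2)$ is a Hardy weight for $B_L$. Let $\eta$ be given by Theorem~\ref{zeros}, and let $(\beta,h)\in U(\eta w)$. Then $\beta=J+2\delta+\zeta$ for some real $J\geq\beta_0$ and some $|\zeta|\leq\eta w$, and $|e^{-2h}|\leq e^{2\eta w}$. By \eqref{magnetised} and Theorem~\ref{zeros}, for every finite $A$,
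\begin{equation}\label{holomorphic}
\la\sigma_A\ra_{B_L}\text{ is holomorphic on }U(\eta w)\text{ and bounded there by }(CL^2)^{|A|}.
\end{equation}
Taking $A=\{o\}$ verifies the first hypothesis of Lemma~\ref{criterion} for $f_L=\theta_L$. The second is Theorem~\ref{decay}. As $2/\xi=2d/(d-8)$, the theorem follows.
\end{proof}

If $G$ is nonamenable, then by Cheeger's inequality a single constant $w>0$ is a Hardy weight for all finite sets. The functions $\theta_L$ are then holomorphic and uniformly bounded on the fixed domain $U(\eta w)$, and Vitali's theorem gives the following by-product.

\begin{corollary}
If $G$ is transitive and nonamenable, then $\theta$ extends analytically to a complex neighbourhood of $(\beta_c,\infty)\times[0,\infty)$.
\end{corollary}

This conclusion cannot hold for all the graphs of Theorem~\ref{main}: on $\Z^d$ at low temperature, $\theta$ has no analytic continuation in $h$ through $0$ \cite{Isakov}. Since our argument treats $\beta$ and $h$ alike, analyticity in $\beta$ on general amenable graphs requires a further idea, and we leave it open.

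\section{Smoothness of the correlations}\label{sec other}

The estimates above apply to every local observable of the plus state.

\begin{theorem}\label{correlations}
Let $G$ be a transitive graph satisfying \eqref{growth}. For every finite $A\subset V$, the conclusions of Theorem~\ref{main} hold for $\la\sigma_A\ra$ in place of $\theta$.
\end{theorem}
\begin{proof}
Choose $r$ with $A\subset B_r$, and let $L>r$. By the FKG inequality, the measure $\la\cdot\ra_{B_L}$ stochastically dominates the plus state. Under a monotone coupling $\sigma\geq\sigma'$ of the two, we have $|\sigma_A-\sigma'_A|\leq\sum_{x\in A}(\sigma_x-\sigma'_x)$. Since $B(x,L-r)\subset B_L$ for $x\in A$, transitivity gives
\[
|\la\sigma_A\ra_{B_L}-\la\sigma_A\ra|\leq\sum_{x\in A}\big(\la\sigma_x\ra_{B_L}-\theta\big)\leq|A|\,(\theta_{L-r}-\theta).
\]
Thus Theorem~\ref{decay} and \eqref{holomorphic} verify the hypotheses of Lemma~\ref{criterion} for $f_L=\la\sigma_A\ra_{B_L}$.
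\end{proof}

When $G$ is amenable, choose finite sets $\Lambda_n$ with $|\partial\Lambda_n|/|\Lambda_n|\to0$. The \emph{free energy} is $\psi=\lim_n|\Lambda_n|^{-1}\log Z_{\Lambda_n}$, where
\[
Z_\Lambda(\beta,h)=\sum_\sigma\exp\Big(\beta\sum_{uv\text{ meeting }\Lambda}\sigma_u\sigma_v+h\sum_{u\in\Lambda}\sigma_u\Big)
\]
and $\sigma=1$ outside $\Lambda$.

\begin{theorem}
Let $G$ be an amenable transitive graph satisfying \eqref{growth}. Then $\psi$ is $C^\infty$ on $(\beta_c,\infty)\times[0,\infty)$.
\end{theorem}
\begin{proof}
For each $r$, all but a vanishing proportion of the vertices $u\in\Lambda_n$ satisfy $B(u,r)\subset\Lambda_n$. For such $u$, every correlation $\la\sigma_A\ra_{\Lambda_n}$ lies between $\la\sigma_A\ra$ and $\la\sigma_A\ra_{B(u,r)}$. Letting $n\to\infty$ and then $r\to\infty$, we see that the partial derivatives of $|\Lambda_n|^{-1}\log Z_{\Lambda_n}$ in $\beta$ and $h$ converge boundedly to
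\[
\epsilon(\beta,h):=\frac12\sum_{v\sim o}\la\sigma_o\sigma_v\ra\qquad\text{and}\qquad\theta(\beta,h)
\]
respectively. Hence
\[
\psi(\beta,h)=\log2+\int_0^\beta\epsilon(b,0)\,db+\int_0^h\theta(\beta,s)\,ds,
\]
and the claim follows from Theorems~\ref{main} and~\ref{correlations}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.}, 334, 2015.

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111, 1987.

\bibitem{Bodineau} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields}, 132, 2005.

\bibitem{CSC} T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana}, 9, 1993.

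\bibitem{DG} L.~D'Alimonte and L.~Gassmann. Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation. arXiv:2604.18558.

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, 186, 2023.

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R. Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.}, 374, 2020.

\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.}, 169, 2020.

\bibitem{Dunlop} F.~Dunlop. Zeros of partition functions via correlation inequalities. \emph{J. Stat. Phys.}, 17, 1977.

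\bibitem{FV} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{Griffiths} R.~B. Griffiths. Nonanalytic behavior above the critical point in a random Ising ferromagnet. \emph{Phys. Rev. Lett.}, 23, 1969.

\bibitem{GPPS} T.~S. Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for Ising double random currents. arXiv:2610.20583.

\bibitem{HH} J.~Hermon and T.~Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.}, 224, 2021.

\bibitem{Hutchcroft} T.~Hutchcroft. Continuity of the Ising phase transition on nonamenable groups. arXiv:2007.15625.

\bibitem{Isakov} S.~N. Isakov. Nonanalytic features of the first order phase transition in the Ising model. \emph{Comm. Math. Phys.}, 95, 1984.

\bibitem{Kesten} H.~Kesten. Analyticity properties and power law estimates of functions in percolation theory. \emph{J. Stat. Phys.}, 25, 1981.

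\bibitem{LP} J.~L. Lebowitz and O.~Penrose. Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems. \emph{Comm. Math. Phys.}, 11, 1968.

\bibitem{LY} T.~D. Lee and C.~N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.}, 87, 1952.

\bibitem{LS} E.~H. Lieb and A.~D. Sokal. A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \emph{Comm. Math. Phys.}, 80, 1981.

\bibitem{LMS} R.~Lyons, B.~Morris and O.~Schramm. Ends in uniform spanning forests. \emph{Electron. J. Probab.}, 13, 2008.

\bibitem{MP} S.~Martineau and C.~Panagiotis. Percolation on graphs of polynomial growth is local: analyticity, supercritical sharpness, isoperimetry. Preprint.

\bibitem{Ott} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.}, 377, 2020.

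\bibitem{PG} C.~Panagiotis and A.~Georgakopoulos. Analyticity of the percolation density $\theta$ in all dimensions. arXiv:2001.09178.

\bibitem{Raoufi} A.~Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.}, 48, 2020.

\bibitem{Ruelle} D.~Ruelle. Extension of the Lee--Yang circle theorem. \emph{Phys. Rev. Lett.}, 26, 1971.

\bibitem{Timar} \'A.~Tim\'ar. Neighboring clusters in Bernoulli percolation. \emph{Ann. Probab.}, 34, 2006.

\bibitem{Woess} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

\end{thebibliography}
\end{document}
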